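\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Modified Scattering on Arbitrary Waveguides]{Modified Scattering for Cubic NLS on Waveguides with Arbitrary Cross-Section}
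\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic nonlinear Schr\"odinger equation on $\R\times M$, where $M$ is any closed Riemannian manifold of dimension at most three or any smooth compact surface with boundary. With no condition on the spectrum of $M$, we prove that small localized solutions decay at the linear rate in $L^\infty_xH^1_y$ and undergo modified scattering, and we construct modified wave operators. The asymptotic dynamics is the cubic equation on $M$ with a coupling of size $1/t$. It reduces to the resonant system when the small divisors of $M$ have a polynomial lower bound, and this reduction fails on a residual set of flat two-tori. This resolves the small divisor problem for irrational tori raised by Hani, Pausader, Tzvetkov and Visciglia, in transverse dimension at most three.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
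\tableofcontents

\section{Introduction}\label{sec:intro}
We consider the cubic nonlinear Schr\"odinger equation on a waveguide,
\begin{equation}\label{main}
 i\partial_tu+\partial_x^2u+\Delta u=\sigma|u|^2u,\qquad u(t=0)=u_0 .
\end{equation}
Here $(x,y)\in\R\times M$, $\sigma=\pm1$, and $\Delta$ is the Laplace--Beltrami operator of a compact manifold $M$. Smooth localized solutions conserve the mass and the energy
\[
 \int_{\R\times M}|u|^2,\qquad \int_{\R\times M}|\partial_xu|^2+|\nabla_y u|^2+\frac\sigma2|u|^4 .
\]
Only one direction is dispersive, so the nonlinearity is long-range. We first describe the large-time behavior of small solutions for a general $M$. We then examine when this behavior is given by the resonant system of $M$.

\medskip

The cross-sections that we allow are the following.
\begin{definition}\label{def:M}
A \emph{cross-section} is a smooth compact Riemannian manifold $M$ of dimension $n$ such that either $n\le3$ and $\partial M=\emptyset$, or $n\le2$ and $\Delta$ carries the Dirichlet or the Neumann condition. We put $A=1-\Delta$ and $\cH^k=D(A^{k/2})$.
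\end{definition}
This includes every physical waveguide $\R\times\Omega\subset\R^3$ with $\Omega$ smooth and bounded. We use the spaces
\[
 X=\{f:\la x\ra f\in L^2(\R;\cH^2)\},\qquad \cB=(C_b\cap L^2)(\R;\cH^2),
\]
the change of variables
\[
 (\cA(t)w)(x,y)=(2it)^{-\frac12}e^{\frac{ix^2}{4t}}\,w\Big(\frac{x}{2t},y\Big),
\]
and the \emph{limit equation}
\begin{equation}\label{eq:limit}
 i\partial_tG+\Delta G=\frac{\sigma}{2t}|G|^2G,\qquad t\ge1 .
\end{equation}
In \eqref{eq:limit} the variable $\xi=x/2t$ is only a parameter.

\begin{theorem}\label{thm:direct}
Let $M$ be a cross-section. There is $\eps_0>0$ such that, if $\|u_0\|_X\le\eps\le\eps_0$, then \eqref{main} has a unique solution $u\in L^4_{\rm loc}([0,\infty);L^\infty_x\cH^2)$ with $e^{-it\partial_x^2}u\in C([0,\infty);X)$. It satisfies
\begin{equation}\label{eq:decay}
 \|u(t)\|_{L^\infty_x\cH^1}\lesssim\eps\,t^{-\frac12},\qquad t\ge1 .
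\end{equation}
Moreover, there is a unique solution $G\in C([1,\infty);\cB)$ of \eqref{eq:limit} such that
\begin{equation}\label{eq:asymp}
 \|\cA(t)^{-1}u(t)-G(t)\|_{\cB}\lesssim\eps\,t^{-\frac16},\qquad t\ge1 .
\end{equation}
\end{theorem}
Thus $u(t)-\cA(t)G(t)$ is $O(t^{-1/6})$ in $L^2_x\cH^2$ and $O(t^{-2/3})$ in $L^\infty(\R\times M)$. Since \eqref{eq:limit} conserves $\|G(t,\xi)\|_{L^2(M)}$, the rate \eqref{eq:decay} is sharp for every nonzero solution.

When $M$ is a point, \eqref{eq:limit} produces the logarithmic phase correction of the one-dimensional theory \cite{Oz,HN,LS,KP,IT}. On $\R^m\times M$ with $m\ge2$, small solutions scatter for every compact $M$ \cite{TV}. The long-range case was first treated by Hani--Pausader--Tzvetkov--Visciglia \cite{HPTV}, who proved modified scattering to the resonant system for square tori of dimension at most four. They observed that their argument also covers $S^2$ and $S^3$, and that its extension to irrational tori is unclear because of small denominators \cite[Remark 1.3]{HPTV}.

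Later work has relied on special spectra or on non-resonance conditions. Hani--Thomann \cite{HT} treated a harmonic trap, and Gr\'ebert--Paturel--Thomann \cite{GPT} a generic convolution potential on the torus. Wilson--Yu \cite{WY} bounded Sobolev norms, with a loss of derivatives, on irrational waveguides. Camps--Staffilani \cite{CS} proved modified scattering and uniform Sobolev bounds for Diophantine non-rectangular tori, at a regularity that depends on the Diophantine exponent. For square tori, Liu \cite{Liu} used wave packets to describe the asymptotics by the cubic dynamics on the torus, as in \eqref{eq:limit}.

\medskip

Theorem \ref{thm:direct} defines the \emph{modified scattering map} $S:u_0\mapsto G(1)$. Our second result inverts it.
\begin{theorem}\label{thm:wave}
If $\eps_0$ is small enough, $S$ is injective on $\{\|u_0\|_X\le\eps_0\}$. There is $\eps_1>0$ such that every $G_1$ with $\|G_1\|_{H^2(\R;\cH^2)}\le\eps\le\eps_1$ equals $S(u_0)$ for some $u_0$ with $\|u_0\|_X\lesssim\eps$.
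\end{theorem}

We next compare \eqref{eq:limit} with the \emph{resonant system}
\begin{equation}\label{eq:res}
 i\partial_\tau Z=\frac\sigma2\,\cR(Z),\qquad
 \cR(Z)=\lim_{L\to\infty}\frac1L\int_0^Le^{-is\Delta}\big(|e^{is\Delta}Z|^2e^{is\Delta}Z\big)\,ds .
\end{equation}
Let $d(K)$ be the minimum of $1$ and of all nonzero numbers $|\lambda_1-\lambda_2+\lambda_3-\lambda_4|$, where the $\lambda_j\le K$ are eigenvalues of $-\Delta$.

\begin{theorem}\label{thm:res}
Let $u$ and $G$ be as in Theorem \ref{thm:direct}.
\begin{enumerate}
\item[(i)] Let $Z^t$ solve \eqref{eq:res} with $Z^t(\log t)=e^{-it\Delta}G(t)$. For every cross-section and every $\Lambda>1$,
\[
 \lim_{t\to\infty}\ \sup_{t\le t'\le\Lambda t}\big\|\cA(t')^{-1}u(t')-e^{it'\Delta}Z^t(\log t')\big\|_{L^\infty_\xi L^2_y}=0 .
\]
\item[(ii)] Suppose that $d(K)\ge cK^{-a}$ for all $K\ge1$, with $a,c>0$. If $\eps$ is small in terms of $M,a,c$, there are $\gamma>0$ and solutions $Z(\cdot,\xi)\in C([0,\infty);\cH^1)$ of \eqref{eq:res} such that
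\[
 \big\|\cA(t)^{-1}u(t)-e^{it\Delta}Z(\log t)\big\|_{(L^2\cap L^\infty)(\R;\cH^1)}\lesssim\eps\,t^{-\gamma}.
\]
\end{enumerate}
\end{theorem}
The hypothesis of (ii) holds for spheres, for rational tori and for almost every flat torus. It cannot be removed.

\begin{theorem}\label{thm:liouville}
Let $M=\R^2/2\pi\Z^2$ carry the flat metric for which $-\Delta$ has the symbol
\[
 Q(k)=k_1^2+2\beta_1k_1k_2+\beta_2k_2^2,\qquad \beta_2>\beta_1^2 .
\]
Assume that $1,\beta_1,\beta_2$ are rationally independent and that
\begin{equation}\label{eq:liouville}
 |k_1+\beta_1k_2|\le e^{-|k|^5}\quad\text{for infinitely many }k\in\Z^2 .
\end{equation}
Then there are arbitrarily small $u_0\in X$ such that no family $Z(\cdot,\xi)\in C([0,\infty);\cH^1)$ of solutions of \eqref{eq:res} satisfies
\[
 \lim_{t\to\infty}\big\|\cA(t)^{-1}u(t)-e^{it\Delta}Z(\log t)\big\|_{L^\infty_\xi L^2_y}=0 .
\]
\end{theorem}
These assumptions hold for a residual set of $(\beta_1,\beta_2)$.

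As far as we know, Theorems \ref{thm:direct} and \ref{thm:wave} are the first results on sharp decay and modified scattering that require nothing of the transverse spectrum. Their proofs contain no normal form in $y$, so no divisor appears. The weak norm $L^\infty_\xi\cH^1$ is controlled by the energy of \eqref{eq:limit}. This norm does not dominate $\|u\|_{L^\infty}$ when $n\ge2$, and we compensate by showing that $|u|^2$ acts as a potential of size $\eps^2/t$ on average over time intervals of length $\sqrt t$. The bootstrap between a bounded weak norm and a slowly growing strong norm follows \cite{HN}. The choice of the weak norm, and the use of local-in-time estimates on the cross-section, come from \cite{HPTV}. We do not treat large data, three-dimensional cross-sections with boundary, or the tori of dimension at least four that appear in \cite{HPTV,CS}.

\subsection*{Notation}
\begin{itemize}
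\item Implicit constants depend only on $M$ unless stated otherwise. A norm without a subscript is an $L^2$ norm in the spatial variables.
\item We write $Y=H^1(\R;\cH^2)$. The spaces $\cH^2$, $\cB$, $Y$ and $H^2(\R;\cH^2)$ are Banach algebras, stable under conjugation, and $Y\subset\cB$.
\item For dyadic $N\ge1$ we put $f_N=\mathbf 1_{[N,2N)}(A^{1/2})f$.
\item We fix $\delta=10^{-3}$ and the times $t_0=1$, $t_{j+1}=t_j+\sqrt{t_j}$. Note that
\begin{equation}\label{eq:tj}
 \sum_{t\le t_j\le\Lambda t}t_j^{-\frac12}\lesssim1+\log\Lambda\qquad(t,\Lambda\ge1).
\end{equation}
\item Evolution equations are understood in the Duhamel sense.
\end{itemize}

\section{Linear theory: the flow on $M$ and the operator $V(t)$}\label{sec:lin}
\subsection{The Schr\"odinger group on $M$}
Let $I$ be an interval of length one. We use the Strichartz estimates
\begin{align}
 \|e^{it\Delta}f_N\|_{L^2(I;L^6(M))}&\lesssim N^{\frac12}\|f_N\|\qquad(n=3),\label{eq:str3}\\
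 \|e^{it\Delta}f_N\|_{L^4(I\times M)}&\lesssim N^{\frac13}\|f_N\|\qquad(n=2).\label{eq:str2}
\end{align}
For closed manifolds they follow from \cite[Theorem 1]{BGT}. For surfaces with boundary, \eqref{eq:str2} is proved in \cite{BSS}. The Gagliardo--Nirenberg inequality $\|v\|_{L^\infty}\lesssim\|v\|_{L^{2n}}^{3/4}\|Av\|_{L^{2n}}^{1/4}$ then gives
\begin{equation}\label{eq:L2Linf}
 \|e^{it\Delta}f_N\|_{L^2(I;L^\infty(M))}\lesssim N^{a_n}\|f_N\|,\qquad a_1=\tfrac12,\quad a_2=\tfrac56,\quad a_3=1 .
\end{equation}

\begin{proposition}\label{prop:bilinear}
On every cross-section,
\begin{align}
 \|(e^{it\Delta}f)(e^{it\Delta}h)\|_{L^2(I\times M)}&\lesssim\|f\|_{\cH^1}\|h\|,\label{eq:bil}\\
 \|\nabla e^{it\Delta}f\|_{L^4(I\times M)}^2&\lesssim\|f\|_{\cH^1}\|f\|_{\cH^2}.\label{eq:L4}
\end{align}
\end{proposition}
For $n=3$, the estimate \eqref{eq:bil} is known for each pair of dyadic pieces; see \cite{BGT,Hani}. To sum the pieces we need a gain for separated frequencies, of the kind used on tori in \cite{HTT}. We derive it from local smoothing on small balls.

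\begin{lemma}\label{lem:ball}
Let $M$ be closed and $K\ge N\ge N_0(M)$. Let $J$ be an interval of length $N^{-2}$ and $B$ a ball of radius $N^{-1}$. Then
\[
 \frac1{|J|}\int_J\int_B|e^{it\Delta}h_K|^2\lesssim\theta\,\|h_K\|^2,\qquad\theta:=\frac NK+\frac1N .
\]
\end{lemma}
\begin{proof}
Put $r=N^{-1}$ and $v=e^{it\Delta}h_K$. Let $\rho$ be the distance to the center of $B$, and let $b=\chi(\rho)\sqrt{r^2+\rho^2}$, where $\chi$ is a fixed cutoff that equals one near zero and is supported below the injectivity radius. In normal coordinates one checks that
\[
 |\nabla b|\lesssim1,\qquad|\Delta^2b|\lesssim r^{-3},\qquad \operatorname{Hess}b\ge c\,r^{-1}\mathbf 1_{2B}-C .
\]
Integrate over $J$ the virial identity
\[
 \frac d{dt}\operatorname{Im}\int\bar v\,\nabla b\cdot\nabla v=2\int\operatorname{Hess}b(\nabla v,\nabla\bar v)-\frac12\int\Delta^2b\,|v|^2 .
\]
This gives $r^{-1}\int_J\int_{2B}|\nabla v|^2\lesssim(K+r^2K^2+r^{-1})\|h_K\|^2$, and hence
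\begin{equation}\label{eq:ballgrad}
 \frac1{|J|}\int_J\int_{2B}|\nabla v|^2\lesssim K^2\theta\,\|h_K\|^2 .
\end{equation}
Take a cutoff $\phi$ with $\mathbf 1_B\le\phi\le\mathbf 1_{2B}$ and $|\nabla\phi|\lesssim N$, and set $z=A^{-1}v$. Integration by parts gives
\[
 \int\phi^2|v|^2\le\|z\|\|v\|+\|\phi\nabla z\|\|\phi\nabla v\|+CN\|\nabla z\|\|v\| .
\]
The first and last terms are $O(\frac NK\|h_K\|^2)$. For the middle term, average over $J$ and apply \eqref{eq:ballgrad} to both $v$ and $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bilinear}]
Write $u_N=e^{it\Delta}f_N$ and $v_K=e^{it\Delta}h_K$. Since $\|\nabla v\|_{L^4}^2\lesssim\|v\|_{L^\infty}\|v\|_{\cH^2}$, \eqref{eq:L2Linf} gives $\|\nabla u_N\|_{L^4(I\times M)}\lesssim N^{3/2}\|f_N\|$. Now \eqref{eq:L4} follows from
\[
 \sum_NN^{\frac32}\|f_N\|\lesssim\|f\|_{\cH^1}^{\frac12}\|f\|_{\cH^2}^{\frac12}.
\]
For $n\le2$, \eqref{eq:bil} follows by summing \eqref{eq:L2Linf}.

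Let $n=3$. We claim that
\begin{equation}\label{eq:gain}
 \|u_Nv_K\|_{L^2(I\times M)}\lesssim\theta^{\frac16}N\|f_N\|\|h_K\|,\qquad K\ge N .
\end{equation}
For $N<N_0$ this follows from \eqref{eq:L2Linf}. Otherwise, split $I$ into intervals $J$ of length $N^{-2}$, and cover $M$ by balls $B_l$ of radius $N^{-1}$ with bounded overlap. For a fixed $J$ put
\[
 m_l=\frac1{|J|}\int_J\int_{B_l}|v_K|^2,\qquad s_l=\sup_{J\times B_l}|u_N| .
\]
Then $\sum m_l\lesssim\|h_K\|^2$, and $m_l\lesssim\theta\|h_K\|^2$ by Lemma \ref{lem:ball}. H\"older's inequality gives
\[
 \frac1{|J|}\int_J\int_M|u_Nv_K|^2\le\sum_ls_l^2m_l\lesssim\theta^{\frac13}\|h_K\|^2\Big(\sum_ls_l^6\Big)^{\frac13}.
\]
The rescaled embeddings $W^{1,1}(J)\subset L^\infty(J)$ and $W^{1,6}(B_l)\subset L^\infty(B_l)$, together with $\partial_tu_N=i\Delta u_N$ and $\|\nabla v\|_{L^6}^2\lesssim\|v\|_{L^6}\|Av\|_{L^6}$, give
\[
 \Big(\sum_ls_l^6\Big)^{\frac16}\lesssim\frac{N^{1/2}}{|J|}\int_J\sum_{k=0}^2N^{-2k}\|A^ku_N\|_{L^6(M)}\,dt .
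\]
Squaring, summing over $J$ and using \eqref{eq:str3}, we obtain \eqref{eq:gain}.

Set $p_K=\sum_{N\le K/8}u_Nv_K$. By \eqref{eq:gain}, $\|p_K\|_{L^2(I\times M)}\lesssim\|f\|_{\cH^1}\|h_K\|$ on every unit interval. Choose $\psi\in\mathcal S(\R)$ with $|\psi|\ge1$ on $I$ and $\operatorname{supp}\widehat\psi\subset[-1,1]$. The time frequencies of $\psi p_K$ lie in $[-5K^2,-K^2/2]$, and these intervals have bounded overlap. Therefore
\[
 \Big\|\sum_Kp_K\Big\|_{L^2(I\times M)}^2\lesssim\sum_K\|\psi p_K\|_{L^2(\R\times M)}^2\lesssim\|f\|_{\cH^1}^2\|h\|^2 .
\]
In the remaining terms $N\ge K/4$. Applying \eqref{eq:L2Linf} to $v_K$ bounds each of them by $\frac KN\,N\|f_N\|\|h_K\|$, and Schur's test sums these bounds.
\end{proof}

\subsection{The operator $V(t)$ and admissible profiles}
Let $\mathcal F$ be the unitary Fourier transform in $x$, and put $V(t)=e^{-i\partial_\xi^2/4t}$. Then $e^{it\partial_x^2}=\cA(t)V(t)\mathcal F$. The operator $V(t)$ is unitary on $L^2(\R;\cH^k)$ and on $Y$. By Plancherel and Cauchy--Schwarz in the variable dual to $\xi$, for $t\ge1$,
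\begin{equation}\label{eq:V}
 \|(V(t)^{\pm1}-1)f\|_{\cB}\lesssim t^{-\frac14}\|f\|_Y,\qquad
 \|(V(t)-1)f\|_Y\lesssim t^{-\frac12}\|f\|_{H^2(\R;\cH^2)} .
\end{equation}

\begin{definition}\label{def:adm}
Let $1<T\le\infty$. A function $g\in C([1,T);\cH^2)$ is an \emph{admissible path of size $\eta$} if
\[
 \|g(t)\|_{\cH^1}\le\eta,\qquad\|g(t)\|_{\cH^2}\le\eta t^\delta,\qquad\|(i\partial_t+\Delta)g(t)\|_{\cH^2}\le\eta t^{-\frac12}.
\]
A function $g\in C([1,T);Y)$ is an \emph{admissible profile of size $\eta$} if every $g(\cdot,\xi)$ is an admissible path of size $\eta$ and $\|g(t)\|_Y\le\eta t^{10\delta}$.
\end{definition}
We treat the two cases together, with the following notation:
\[
\begin{array}{lllll}
 \text{path:}&w=g,&D=\Delta,&\cE^k=\cH^k,&\cE=\cH^2;\\[2pt]
 \text{profile:}&w=V(t)g,&D=\Delta+\frac1{4t^2}\partial_\xi^2,&\cE^k=L^2(\R;\cH^k),&\cE=Y .
\end{array}
\]
For a profile, \eqref{eq:V} gives $\|w(t)\|_{L^\infty_\xi\cH^2}\lesssim\eta t^\delta$. We always assume $\eta\le\eta_0$, where $\eta_0(M)$ is small.

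The next lemma takes the place of an $L^\infty$ bound on $w$.
\begin{lemma}\label{lem:potential}
Let $g$ be admissible of size $\eta$, let $s\ge1$, and let $I\subset[s,s+\sqrt s]\cap[1,T)$ be an interval. If $(i\partial_t+D)h=f$ on $I$, then
\[
 \|wh\|_{L^2(I;\cE^0)}\lesssim\eta\,s^{\frac14}\Big(\inf_I\|h\|+\int_I\|f\|\,dt\Big).
\]
\end{lemma}
\begin{proof}
By Duhamel's formula and Minkowski's inequality we may assume $f=0$. Let $w^0(t)=e^{i(t-s)\Delta}g(s)$. Admissibility and \eqref{eq:V} give
\begin{equation}\label{eq:freeze}
 \|w(t)-w^0(t)\|_{\cH^2}\lesssim\eta\qquad(t\in I),
\end{equation}
uniformly in $\xi$. We may therefore replace $w$ by $w^0$. For a path, the lemma now follows from \eqref{eq:bil} on $O(\sqrt s)$ unit intervals.

For a profile, $h(t)=V(t)e^{it\Delta}h_0$. Split $h=h^{\rm lo}+h^{\rm hi}$ by a sharp cutoff at $\xi$-frequency $s^{7/4}$. The smoothing estimate \cite{KPV}
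\[
 \sup_\xi\int_\R\big|\,|\partial_\xi|^{\frac12}e^{ir\partial_\xi^2}k(\xi)\big|^2dr\lesssim\|k\|^2
\]
holds for Hilbert-valued $k$. With $r=-1/4t$ it gives
\[
 \sup_\xi\int_I\|h^{\rm hi}(t,\xi)\|_{L^2(M)}^2\,dt\lesssim s^{2-\frac74}\|h_0\|^2 .
\]
Since $\|w^0(t,\xi)\|_{L^\infty(M)}\lesssim\|g(s,\xi)\|_{\cH^2}$, we obtain
\[
 \|w^0h^{\rm hi}\|_{L^2(I;\cE^0)}^2\lesssim s^{\frac14}\|g(s)\|_Y^2\|h_0\|^2\lesssim\eta^2s^{\frac12}\|h_0\|^2 .
\]

It remains to prove $\|w^0h^{\rm lo}\|_{L^2(I';\cE^0)}\lesssim\eta\|h_0\|$ for each unit interval $I'\subset[s,\infty)$. Let $\ell=s^{-1/4}$ and take a smooth partition $\sum\chi_j^2=1$ with $\chi_j(\xi)=\chi(\xi/\ell-j)$, $\chi\in C_c^\infty$. On the support of $\chi_j$,
\[
 \|w^0(t,\xi)-w^0(t,j\ell)\|_{\cH^2}\lesssim\ell^{\frac12}\|g(s)\|_Y\lesssim\eta .
\]
The weight $w^0(t,j\ell)$ does not depend on $\xi$, so it commutes with the unitary operator $V(t)$. Hence \eqref{eq:bil} and Duhamel's formula give
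\[
 \|w^0\chi_jh^{\rm lo}\|_{L^2(I';\cE^0)}\lesssim\eta\Big(\|\chi_jh^{\rm lo}(\inf I')\|+\int_{I'}\frac{\|(2\chi_j'\partial_\xi+\chi_j'')h^{\rm lo}\|}{4t^2}\,dt\Big).
\]
The $\ell^2_j$ norm of the right side is $\lesssim\eta\big(1+s^{-2}(\ell^{-1}s^{7/4}+\ell^{-2})\big)\|h_0\|\lesssim\eta\|h_0\|$.
\end{proof}

\subsection{The linearized flow}
Let $\cU(t,s)$ be the real-linear propagator of
\begin{equation}\label{eq:linearized}
 (i\partial_t+D)h=\frac\sigma{2t}\cL_wh,\qquad\cL_wh=2|w|^2h+w^2\bar h .
\end{equation}

\begin{proposition}\label{prop:propagator}
Let $g$ be admissible, let $s,t\in[1,T)$, and put $\Theta=\max(s,t)$. Then
\[
 \|\cU(t,s)\|_{\cE^2\to\cE^2}\lesssim\Theta^{9\delta},\qquad\|\cU(t,s)\|_{\cE\to\cE}\lesssim\Theta^{\frac1{20}} .
\]
\end{proposition}
\begin{proof}
We begin in $\cE^0$. On an interval $I\subset[t_j,t_{j+1}]$ we have $\int_It^{-1}\|w\|_{L^\infty}^2\,dt\lesssim\eta^2$. Thus $\|h\|$ varies by a bounded factor on $I$, and the right side of \eqref{eq:linearized} is $O(\inf_I\|h\|)$ in $L^1(I;\cE^0)$. By Lemma \ref{lem:potential},
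\[
 \int_I\Big|\frac d{dt}\|h\|^2\Big|\,dt\le t_j^{-1}\|wh\|_{L^2(I;\cE^0)}^2\lesssim\eta^2t_j^{-\frac12}\inf_I\|h\|^2 .
\]
With \eqref{eq:tj} this gives $\|\cU(t,s)\|_{\cE^0\to\cE^0}\lesssim\Theta^{C\eta^2}$.

Next, $Ah$ solves \eqref{eq:linearized} with the source $\frac\sigma{2t}[A,\cL_w]h$. As $n\le3$,
\[
 \|\nabla h\|_{L^3(M)}+\|h\|_{L^\infty(M)}\lesssim\|h\|_{\cH^0}^{\frac14}\|h\|_{\cH^2}^{\frac34},
\]
and therefore $\|[A,\cL_w]h\|\lesssim\eta^2t^{2\delta}\|h\|_{\cE^0}^{1/4}\|h\|_{\cE^2}^{3/4}$. Suppose that $\|h(s)\|_{\cE^2}=1$, and let $m$ be the supremum of $\|h\|_{\cE^2}$ between $s$ and $t$. Duhamel's formula gives
\[
 m\lesssim\Theta^{C\eta^2}\big(1+\Theta^{2\delta+C\eta^2/4}m^{\frac34}\big).
\]
Hence $m\lesssim\Theta^{8\delta+5C\eta^2}\le\Theta^{9\delta}$ if $\eta_0$ is small.

Finally, for a profile, $\partial_\xi h$ solves \eqref{eq:linearized} with a source bounded in $\cE^2$ by
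\[
 Ct^{-1}\|w\|_{L^\infty_\xi\cH^2}\|w\|_Y\|h\|_{L^\infty_\xi\cH^2}\lesssim t^{-1+11\delta}\|h\|_{\cE^2}^{\frac12}\|h\|_Y^{\frac12}.
\]
If $\|h(s)\|_Y=1$, the supremum $m$ of $\|h\|_Y$ satisfies $m\lesssim\Theta^{9\delta}\big(1+\Theta^{11\delta+9\delta/2}m^{1/2}\big)$. Hence $m\lesssim\Theta^{49\delta}$.
\end{proof}

\section{The direct problem}\label{sec:direct}
This section contains the proof of Theorem \ref{thm:direct}.

\subsection{The limit equation}
We need a priori bounds for approximate solutions, and a way to correct them to exact ones.

\begin{lemma}\label{lem:apriori}
Let $g$ be an admissible path of size $\eta$ with $(i\partial_t+\Delta)g=\frac\sigma{2t}|g|^2g+R$. Put $\mu=\|g(1)\|_{\cH^2}+\int_1^T\|R\|_{\cH^2}\,dt$. Then
\[
 \|g(t)\|_{\cH^1}\lesssim\mu,\qquad\|g(t)\|_{\cH^2}\lesssim\mu\,t^{C\eta^2}.
\]
\end{lemma}
\begin{proof}
The energy $E=\|g\|_{\cH^1}^2+\frac\sigma{4t}\|g\|_{L^4}^4$ is comparable to $\|g\|_{\cH^1}^2$. It satisfies
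\[
 |E'|\lesssim\eta^2t^{-2}E+\|R\|_{\cH^1}E^{\frac12},
\]
which gives the first bound.

Let $s=t_j$ and $I=[s,t]\subset[t_j,t_{j+1}]$, and put $m=\|g(s)\|_{\cH^2}+\int_I\|R\|_{\cH^2}$. The algebra property and Gronwall's inequality give
\[
 \sup_I\|g\|_{\cH^2}+\int_I\|(i\partial_t+\Delta)g\|_{\cH^2}\lesssim m .
\]
Lemma \ref{lem:potential} with $h=Ag$ yields $\|g\,Ag\|_{L^2(I\times M)}\lesssim\eta s^{1/4}m$. With $w^0$ as in \eqref{eq:freeze}, we have $\|g-w^0\|_{\cH^2}\lesssim\min(\eta,m)$. Applying \eqref{eq:L4} to $w^0$ and Sobolev embedding to the other terms, we get
\[
 \|g\|_{L^4(I\times M)}^2+\|\nabla g\|_{L^4(I\times M)}^2\lesssim\eta\,s^{\frac14}m .
\]
Since $|A(|g|^2g)|\lesssim|g|\,(|g||Ag|+|g|^2+|\nabla g|^2)$, it follows that
\[
 \|Ag(t)\|^2\le\|Ag(s)\|^2+C\eta^2s^{-\frac12}m^2+Cm\int_I\|R\|_{\cH^2}.
\]
Hence $\|Ag(t)\|\le(1+C\eta^2s^{-1/2})\|Ag(s)\|+C\int_I\|R\|_{\cH^2}$. Iterate and use \eqref{eq:tj}.
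\end{proof}

The equation \eqref{eq:limit} is locally well posed in the algebra $\cH^2$. A continuity argument based on Lemma \ref{lem:apriori}, with $R=0$, gives the following.
\begin{corollary}\label{cor:fiber}
If $\mu=\|G(1)\|_{\cH^2}$ is small, the solution of \eqref{eq:limit} is global. It is an admissible path of size $O(\mu)$, and $\|G(t)\|_{\cH^2}\lesssim\mu t^{C\mu^2}$.
\end{corollary}

\begin{lemma}\label{lem:correct}
Let $g$ be an admissible path or profile of size $\eta$ on $[1,\infty)$. Suppose that
\[
 (i\partial_t+D)w=\frac\sigma{2t}|w|^2w+R,\qquad\mu:=\int_1^\infty t^{\frac29}\|R\|_{\cE}\,dt\le\eta .
\]
Then $(i\partial_t+D)\widetilde w=\frac\sigma{2t}|\widetilde w|^2\widetilde w$ has a solution on $[1,\infty)$ with $\|\widetilde w-w\|_{\cE}\lesssim\mu t^{-1/6}$. It is the only solution with $\|\widetilde w-w\|_{\cE}=O(t^{-1/6})$. For paths with a common $\eta$, $\widetilde w$ depends continuously on $(g,R)$ for locally uniform convergence in $\cH^2$.
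\end{lemma}
\begin{proof}
Put $q(z)=2w|z|^2+\bar wz^2+|z|^2z$. By Proposition \ref{prop:propagator}, a function $z=O_{\cE}(t^{-1/6})$ gives a solution $\widetilde w=w+z$ exactly when
\begin{equation}\label{eq:fixed}
 z(t)=\int_t^\infty\cU(t,s)\Big[i\Big(\frac\sigma{2s}q(z(s))-R(s)\Big)\Big]ds .
\end{equation}
Use the norm $\|z\|_*=\sup_tt^{1/6}\|z(t)\|_{\cE}$. Since $\frac29-\frac1{20}>\frac16$, the term with $R$ has norm $O(\mu)$. On the ball $\|z\|_*\le r$ we have
\[
 \|q(z)-q(z')\|_{\cE}\lesssim(\eta+r)\,r\,s^{\frac1{100}-\frac13}\|z-z'\|_* .
\]
So the right side of \eqref{eq:fixed} is a contraction on a ball of radius $C\mu$. For any fixed $r$ it is also a contraction on $[T_0,\infty)$ when $T_0$ is large, which gives uniqueness. The tails of the integrals are uniformly small, so each Picard iterate depends continuously on $(g,R)$. The iterates converge uniformly, and the last assertion follows.
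\end{proof}

\subsection{Global well-posedness}
The one-dimensional dispersive estimate holds for $\cH^2$-valued functions, and $e^{it\Delta}$ is unitary on $\cH^2$. Thus, as in \cite{TV},
\[
 \|e^{it(\partial_x^2+\Delta)}f\|_{L^4_tL^\infty_x\cH^2}\lesssim\|f\|_{L^2_x\cH^2}.
\]
The operator $\mathcal J=x+2it\partial_x$ commutes with the linear flow and satisfies $\mathcal J(|u|^2u)=2|u|^2\mathcal Ju-u^2\overline{\mathcal Ju}$. The usual contraction argument, with $u\in L^4_tL^\infty_x\cH^2$ and $u,\mathcal Ju\in C_tL^2_x\cH^2$, gives local existence and uniqueness. It also shows that a solution with $\|e^{-it\partial_x^2}u\|_X\le\eps\ll1$ at one time of $[0,1]$ exists on all of $[0,1]$, with the bound $O(\eps)$.

For $t\ge1$ we set
\[
 w=\cA(t)^{-1}u,\qquad g=V(t)^{-1}w=\mathcal Fe^{-it\partial_x^2}u .
\]
Then $\|w(1)\|_Y=\|g(1)\|_Y\lesssim\eps$, and \eqref{main} becomes
\begin{equation}\label{eq:w}
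 i\partial_tw+\frac1{4t^2}\partial_\xi^2w+\Delta w=\frac\sigma{2t}|w|^2w .
\end{equation}
This equation is locally well posed in $Y$, and a solution continues while its $Y$ norm stays bounded. The profile satisfies
\begin{equation}\label{eq:g}
 (i\partial_t+\Delta)g=\frac\sigma{2t}|g|^2g+R,\qquad
 R=\frac\sigma{2t}\Big[(V^{-1}-1)(|w|^2w)+|w|^2w-|g|^2g\Big].
\end{equation}

\begin{proposition}\label{prop:boot}
If $\eps_0$ is small, then $g$ is an admissible profile of size $O(\eps)$ on $[1,\infty)$, and
\begin{equation}\label{eq:R}
 \|R(t)\|_{\cB}\lesssim\eps^3t^{-\frac54+12\delta}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\eta=K\eps$, with $K$ a large constant, and assume on $[1,T)$ that
\begin{equation}\label{eq:boot}
 \|g\|_{L^\infty_\xi\cH^1}\le\eta,\qquad\|g\|_{L^\infty_\xi\cH^2}\le\eta t^\delta,\qquad\|g\|_Y\le\eta t^{10\delta}.
\end{equation}
The constants below do not depend on $K$. By \eqref{eq:V} we have $\|w\|_{L^\infty_\xi\cH^2}\lesssim\eta t^\delta$, so $\||w|^2w\|_Y\lesssim\eta^3t^{12\delta}$. Using \eqref{eq:V} again, we get $\|R\|_{\cB}\lesssim\eta^3t^{-5/4+12\delta}$. By \eqref{eq:g}, $g$ is therefore an admissible profile of size $\eta$.

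Lemma \ref{lem:apriori}, applied for each $\xi$, gives
\[
 \|g\|_{L^\infty_\xi\cH^1}+t^{-C\eta^2}\|g\|_{L^\infty_\xi\cH^2}\lesssim\eps+\eta^3 .
\]
Both $iw$ and $\partial_\xi w$ solve \eqref{eq:linearized}. Hence Proposition \ref{prop:propagator} gives $\|g\|_Y=\|w\|_Y\lesssim\eps t^{9\delta}$. Choosing $K$ large and then $\eps_0$ small improves each bound in \eqref{eq:boot} by a factor of two. Thus we may take $T=\infty$.
\end{proof}

\subsection{Asymptotic behavior}
By \eqref{eq:V} and Proposition \ref{prop:boot},
\begin{equation}\label{eq:wg}
 \|w(t)-g(t)\|_{\cB}\lesssim\eps\,t^{-\frac14+10\delta}.
\end{equation}
This proves \eqref{eq:decay}. Put $\mu(\xi)=\int_1^\infty t^{2/9}\|R(t,\xi)\|_{\cH^2}\,dt$. Since $\frac29<\frac14-12\delta$, \eqref{eq:R} gives $\|\mu\|_{L^2\cap L^\infty}\lesssim\eps^3$. Apply Lemma \ref{lem:correct} to each path $g(\cdot,\xi)$. We obtain a solution $G$ of \eqref{eq:limit}, continuous in $\xi$, with
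\[
 \|G(t,\xi)-g(t,\xi)\|_{\cH^2}\lesssim\mu(\xi)\,t^{-\frac16}.
\]
Together with \eqref{eq:wg} this gives \eqref{eq:asymp}, and in particular $\|G(1)\|_{\cB}\lesssim\eps$. The uniqueness of $G$ follows from Lemma \ref{lem:correct}. Theorem \ref{thm:direct} is proved.

\section{The final-state problem}\label{sec:final}
\begin{proof}[Proof of Theorem \ref{thm:wave}]
Suppose that two solutions $w$ and $w+z$ of \eqref{eq:w}, arising from data of size at most $\eps_0$, have the same $G$. Then $\|z\|_{\cB}\lesssim\eps_0t^{-1/6}$, and $z$ satisfies \eqref{eq:fixed} in $\cE^2=L^2(\R;\cH^2)$ with $R=0$. Since $\|q(z)\|_{\cE^2}\lesssim\eps_0^2t^{\delta-1/6}\|z\|_{\cE^2}$, Proposition \ref{prop:propagator} gives
\[
 \sup_tt^{\frac16}\|z\|_{\cE^2}\lesssim\eps_0^2\sup_tt^{\frac16}\|z\|_{\cE^2}.
\]
Hence $z=0$, and $S$ is injective.

Now let $\|G_1\|_{H^2(\R;\cH^2)}\le\eps$, and let $G$ solve \eqref{eq:limit} with $G(1)=G_1$. By Corollary \ref{cor:fiber}, every $G(\cdot,\xi)$ is an admissible path of size $O(\eps)$, and $\|G(t)\|_{\cB}\lesssim\eps t^\delta$. The flow of \eqref{eq:limit} is smooth on $\cH^2$, so we may differentiate in $\xi$. For each $\xi$, the derivative $\partial_\xi G$ solves \eqref{eq:linearized}. Proposition \ref{prop:propagator} gives $\|\partial_\xi G\|_{\cB}\lesssim\eps t^{9\delta}$. The second derivative solves the same equation with a source of size $O(\eps^3t^{-1+19\delta})$ in $L^2(\R;\cH^2)$. Therefore
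\[
 \|G(t)\|_Y\lesssim\eps t^{9\delta},\qquad\|G(t)\|_{H^2(\R;\cH^2)}\lesssim\eps t^{28\delta}.
\]
So $G$ is an admissible profile. The function $w=V(t)G$ solves \eqref{eq:w} up to the error
\[
 R=\frac\sigma{2t}\Big[(V-1)(|G|^2G)+|G|^2G-|w|^2w\Big],
\]
and \eqref{eq:V} gives $\|R\|_Y\lesssim\eps^3t^{-3/2+84\delta}$. Lemma \ref{lem:correct} provides an exact solution $\widetilde w$ with $\|\widetilde w-V(t)G\|_Y\lesssim\eps^3t^{-1/6}$. We extend $u=\cA(t)\widetilde w$ to $[0,1]$ by the local theory. Then $\|u_0\|_X\lesssim\eps$, and \eqref{eq:asymp} holds with the given $G$. If $\eps_1$ is small, Theorem \ref{thm:direct} applies and $S(u_0)=G_1$.
\end{proof}

\section{The resonant system}\label{sec:res}
\subsection{Averaging}
We use a quantitative form of Krylov--Bogolyubov averaging; compare \cite{HKM}. Define
\[
 \cN_s(f_1,f_2,f_3)=e^{-is\Delta}\big(e^{is\Delta}f_1\;\overline{e^{is\Delta}f_2}\;e^{is\Delta}f_3\big),\qquad\cN_s(f)=\cN_s(f,f,f).
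\]
This map is bounded from $(\cH^1)^3$ to $L^2$ and from $(\cH^2)^3$ to $\cH^2$. On eigenfunctions, its mean in $s$ keeps exactly the interactions with $\lambda_1-\lambda_2+\lambda_3=\lambda_4$. By density the mean $\cR(f_1,f_2,f_3)$ exists, and it has the same mapping properties. By \eqref{eq:bil} and duality, for $|J|\ge1$,
\begin{equation}\label{eq:tri}
 \Big\|\frac1{|J|}\int_J\cN_s(f_1,f_2,f_3)\,ds\Big\|+\|\cR(f_1,f_2,f_3)\|\lesssim\|f_1\|\,\|f_2\|_{\cH^1}\|f_3\|_{\cH^1}.
\end{equation}
The same bound holds with the $L^2$ norm placed on either of the other factors.

The resonance relation gives $A\cR(Z)=2\cR(AZ,Z,Z)-\cR(Z,AZ,Z)$. Hence $\|\cR(Z)\|_{\cH^2}\lesssim\|Z\|_{\cH^1}^2\|Z\|_{\cH^2}$. Also $\operatorname{Im}\la\cR(Z),AZ\ra=0$, because this quantity is a multiple of the mean of $\partial_s\|e^{is\Delta}Z\|_{L^4}^4$. Thus \eqref{eq:res} is globally well posed in $\cH^2$ and conserves the $\cH^1$ norm. For solutions of size $O(\eps)$ in $\cH^1$,
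\begin{equation}\label{eq:resflow}
 \|Z(\tau)\|_{\cH^2}\le e^{C\eps^2|\tau-\tau'|}\|Z(\tau')\|_{\cH^2},\qquad
 \|(Z-\widetilde Z)(\tau)\|\le e^{C\eps^2|\tau-\tau'|}\|(Z-\widetilde Z)(\tau')\| .
\end{equation}

\begin{lemma}\label{lem:average}
For $|J|\ge1$ and $K\ge1$,
\[
 \Big\|\frac1{|J|}\int_J\cN_s(f)\,ds-\cR(f)\Big\|\lesssim\Big(\frac1K+\frac{K^{15}}{|J|\,d(K^4)}\Big)\|f\|_{\cH^1}^3 .
\]
\end{lemma}
\begin{proof}
Normalize $\|f\|_{\cH^1}=1$. By \eqref{eq:tri}, restricting $f$ to eigenvalues at most $K^2$ costs $O(K^{-1})$. After this restriction $\|\cN_s(f)\|_{\cH^2}\lesssim K^3$. So restricting the output to eigenvalues at most $K^4$ also costs $O(K^{-1})$. By Weyl's law, $O(K^{15})$ terms remain. The resonant terms cancel, and each of the others has mean $O\big(1/(|J|d(K^4))\big)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
By \eqref{eq:asymp} it suffices to approximate $G$. Fix $\xi$, and put $\mu=\|G(1,\xi)\|_{\cH^2}$ and $F=e^{-it\Delta}G(t,\xi)$. Then $i\partial_tF=\frac\sigma{2t}\cN_t(F)$. Corollary \ref{cor:fiber} gives
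\[
 \|F\|_{\cH^1}\lesssim\mu,\qquad\|F\|_{\cH^2}\lesssim\mu t^{C\eps^2},\qquad\|\partial_tF\|_{\cH^2}\lesssim\mu^3t^{-1+3\delta}.
\]
The function
\[
 \omega(t)=t^{-\frac14}+\inf_{K\ge1}\Big(\frac1K+\frac{K^{15}}{\sqrt t\,d(K^4)}\Big)
\]
decreases to zero. On each interval $[t_j,t_{j+1}]$, freeze $F(s)$ and $1/s$ at $s=t_j$ and apply Lemma \ref{lem:average}. An incomplete interval contributes $O(\mu^3t^{-1/2})$. By \eqref{eq:tj},
\[
 \Big\|\int_t^{t'}\big(\cN_s(F(s))-\cR(F(s))\big)\frac{ds}s\Big\|\lesssim_\Lambda\mu^3\omega(t),\qquad t\le t'\le\Lambda t .
\]
Now \eqref{eq:tri} and Gronwall's inequality give
\begin{equation}\label{eq:window}
 \|F(t')-Z^t(\log t')\|\lesssim_\Lambda\mu\,\omega(t),\qquad t\le t'\le\Lambda t .
\end{equation}
This proves (i).

Under the hypothesis of (ii), the choice $K=t^{\gamma_0}$ with $\gamma_0=(32+8a)^{-1}$ shows that $\omega(t)\lesssim t^{-\gamma_0}$. Here and below, constants may depend on $a$ and $c$. Let $Z_l=Z^{e^l}$ for integers $l\ge0$. By \eqref{eq:window} and \eqref{eq:resflow}, for $0\le\tau\le l+1$,
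\[
 \|Z_{l+1}-Z_l\|\lesssim\mu e^{(-\gamma_0+C\eps^2)l},\qquad\|Z_{l+1}\|_{\cH^2}+\|Z_l\|_{\cH^2}\lesssim\mu e^{C\eps^2l}.
\]
For small $\eps$, interpolation gives $\|Z_{l+1}-Z_l\|_{\cH^1}\lesssim\mu e^{-\gamma_0l/3}$ on that interval. The same bound holds for $F(e^\tau)-Z_l(\tau)$ when $l\le\tau\le l+1$. Hence $Z_l$ converges locally uniformly in $\cH^1$ to a solution $Z$ of \eqref{eq:res}, and
\[
 \|F(t)-Z(\log t)\|_{\cH^1}\lesssim\mu\,t^{-\gamma_0/3}.
\]
Since $\|G(1)\|_{\cB}\lesssim\eps$, (ii) follows.
\end{proof}

\subsection{Liouville tori}
Near-resonances on irrational tori were used in \cite{GG} to transfer energy. Here we use one near-resonance at a time to shift the frequency of two fixed low modes. The shift is small, but it lasts long enough to change their phases by a large amount.

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Write $Q(\cdot,\cdot)$ for the bilinear form of $Q$. The interaction of the modes $j_1,j_2,j_3$, with output $j=j_1-j_2+j_3$, has the divisor
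\[
 \nu=Q(j)-Q(j_1)+Q(j_2)-Q(j_3)=2Q(j_1-j_2,j_3-j_2).
\]
By rational independence, $\nu=0$ only if $j_2\in\{j_1,j_3\}$. So \eqref{eq:res} reads
\[
 i\partial_\tau Z_j=\frac\sigma2\Big(2\sum_l|Z_l|^2-|Z_j|^2\Big)Z_j ,
\]
and every Fourier coefficient of a solution has the form $Ce^{i\omega\tau}$ with $\omega\in\R$.

\smallskip
\noindent\emph{Step 1: four modes.} Fix a small $\eps$ and let $\mathbf e=(1,0)$. For large $k$ satisfying \eqref{eq:liouville}, put
\[
 \Omega=2Q(\mathbf e,k)=2(k_1+\beta_1k_2)\ne0,\qquad t_*=\frac1{10|\Omega|},\qquad\vartheta=|k|^{-\frac94}.
\]
Let $(a,b,p,q)$ solve
\begin{align*}
 ia'&=\tfrac\sigma{2t}\big(-|a|^2a+2e^{i\Omega t}bp\bar q\big),&
 ib'&=\tfrac\sigma{2t}\big(-|b|^2b+2e^{-i\Omega t}aq\bar p\big),\\
 iq'&=\tfrac\sigma{2t}\big(-|q|^2q+2e^{i\Omega t}bp\bar a\big),&
 ip'&=\tfrac\sigma{2t}\big(-|p|^2p+2e^{-i\Omega t}aq\bar b\big),
\end{align*}
with $a=b=\eps$ and $p=q=\vartheta$ at $t=t_*$. The quantities $|a|^2+|b|^2$, $|p|^2+|q|^2$ and $|a|^2-|q|^2$ are conserved. So the solution is global, and
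\[
 |a|^2=\eps^2+\varkappa,\quad|b|^2=\eps^2-\varkappa,\quad|p|^2=\vartheta^2-\varkappa,\quad|q|^2=\vartheta^2+\varkappa,\qquad|\varkappa(t)|\le\vartheta^2 .
\]
Let $P=\operatorname{Re}(e^{i\Omega t}bp\bar a\bar q)$ and $\varphi=\arg(ab)-\sigma\eps^2\log t$, with a continuous choice of the argument. Then
\begin{equation}\label{eq:phase}
 \varphi'=-\frac\sigma t\,P\,\big(|a|^{-2}+|b|^{-2}\big).
\end{equation}
The four unknowns have derivatives $O(1/t)$. An integration by parts against $e^{i\Omega t}$ in \eqref{eq:phase} therefore shows that
\begin{equation}\label{eq:philimit}
 \varphi(t)\ \text{has a finite limit as }t\to\infty .
\end{equation}

The system is Hamiltonian, with $H=4P-\frac12(|a|^4+|b|^4+|p|^4+|q|^4)$. Along the solution,
\[
 H=4P-\eps^4-\vartheta^4-2\varkappa^2,\qquad|H'|\le4|\Omega|\,|abpq|\le4|\Omega|\eps^2\vartheta^2 .
\]
Since $\varkappa(t_*)=0$, for $1\le t\le t_*$ we obtain
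\[
 4P\ge\big(4\cos\tfrac1{10}-\tfrac4{10}\big)\eps^2\vartheta^2\ge3\eps^2\vartheta^2 .
\]
By \eqref{eq:phase}, $-\sigma\varphi'\ge\vartheta^2/t$ on this interval. Hence
\begin{equation}\label{eq:drift}
 |\varphi(t_*)-\varphi(\sqrt{t_*})|\ge\tfrac12\vartheta^2\log t_*\gtrsim|k|^{\frac12}.
\end{equation}
Multiplying $(a,b,p,q)$ by constant phases that leave $bp\bar a\bar q$ unchanged, we may assume $a(1),b(1)>0$. This changes $\varphi$ only by a constant.

\smallskip
\noindent\emph{Step 2: exact solutions of the limit equation.} Let $\Gamma=\{0,\mathbf e,k,k+\mathbf e\}$ and $m=2\eps^2+2\vartheta^2$. Define
\[
 (c_0,c_{\mathbf e},c_k,c_{k+\mathbf e})=e^{-i\sigma m\log t}(a,b,p,q),\qquad
 W^k=\sum_{j\in\Gamma}c_j(t)\,e^{ij\cdot y-iQ(j)t}.
\]
The system of Step 1 accounts for all interactions in $\frac\sigma{2t}|W^k|^2W^k$ with $j_2\in\{j_1,j_3\}$, and for those in which $j_1,j_3$ are the two neighbors of $j_2$ in the parallelogram $\Gamma$. In every other interaction, either $j_1=j_3\ne j_2$, or $j_1-j_2$ and $j_3-j_2$ are a side and a diagonal. In both cases $|\nu|\gtrsim1$, uniformly in $k$. Summing over these remaining interactions, set
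\[
 g^k=W^k-\frac\sigma{2t}\sum\nu^{-1}e^{i\nu t}\,c_{j_1}\overline{c_{j_2}}c_{j_3}\,e^{ij\cdot y-iQ(j)t}.
\]
Every term of high frequency contains a factor of size $O(\vartheta)$, and $|k|^2\vartheta\to0$. So, for large $k$, $g^k$ is an admissible path of size $O(\eps)$ that solves \eqref{eq:limit} up to an error $O_{\cH^2}(\eps^3t^{-2})$. Lemma \ref{lem:correct} gives a solution $G^k$ of \eqref{eq:limit} with
\begin{equation}\label{eq:GW}
 \|G^k(t)-W^k(t)\|_{\cH^2}\lesssim\eps^3t^{-\frac16},
\end{equation}
uniformly in $k$.

As $k\to\infty$, the paths $g^k$ and their errors converge locally uniformly in $\cH^2$ to the corresponding objects with $p=q=0$ and $a(1)=b(1)=\eps$. By the continuity statement in Lemma \ref{lem:correct}, $G^k(1)$ converges in $\cH^2$ to some $\phi$ of norm $O(\eps)$.

\smallskip
\noindent\emph{Step 3: the initial datum.} Take $\chi\in C_c^\infty(\R)$ equal to one on $[0,1]$. Take functions $\chi_l\in C_c^\infty((0,1))$ with disjoint supports, each equal to one on an open interval $J_l$. Choose $k_l$ satisfying \eqref{eq:liouville} and tending to infinity so fast that
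\[
 G_1(\xi)=\chi(\xi)\phi+\sum_l\chi_l(\xi)\big(G^{k_l}(1)-\phi\big)
\]
has norm $O(\eps)$ in $H^2(\R;\cH^2)$. By Theorem \ref{thm:wave}, $G_1=S(u_0)$ with $\|u_0\|_X\lesssim\eps$. For $\xi\in J_l$ we have $G(\cdot,\xi)=G^{k_l}$.

Suppose that a family $Z$ as in the theorem exists. By \eqref{eq:asymp} and \eqref{eq:GW}, there is $T_0$, independent of $l$, with the following property. For every $l$ there are constants $C_l\in\mathbb C$ and $\omega_l\in\R$, obtained from $Z_0Z_{\mathbf e}$ at some $\xi\in J_l$, such that the coefficients of $W^{k_l}$ satisfy
\[
 |c_0(t)c_{\mathbf e}(t)-C_le^{i\omega_l\log t}|\le\eps^2/10\qquad(t\ge T_0).
\]
For large $l$ we have $|c_0c_{\mathbf e}|\ge9\eps^2/10$. Hence
\[
 \varphi(t)+(\sigma\eps^2-2\sigma m-\omega_l)\log t
\]
has oscillation at most one on $[T_0,\infty)$. By \eqref{eq:philimit}, the coefficient of $\log t$ vanishes. So $\varphi$ itself has oscillation at most one on $[T_0,\infty)$. This contradicts \eqref{eq:drift} when $l$ is large.
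\end{proof}

\end{document}
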